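# The unbalanced Zarankiewicz threshold is linear, and extremal $K_{s,t}$-free graphs exist for $t\ge 4.76^s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conlon asked whether the Kővári–Sós–Turán bound $z(m,n;s,t)=O(mn^{1-1/s}+n)$ is tight whenever $\log_n m\le t/s$. We settle this question up to a factor depending only on $s$: the largest admissible value of $\log_n m$ is $\Theta_s(t)$. We also prove that $\mathrm{ex}(n,K_{s,t})=\Theta(n^{2-1/s})$ for $t\ge 4.76^s$ and $s$ large, and that $z(n,n;s,t)=\Theta(n^{2-1/s})$ for $t\ge 2^{s+o(s)}$. These improve Bukh's bases $9$ and $3$. The base $2$ is optimal among constructions that come from complex hypersurfaces.

## 1. Introduction

Let $z(m,n;s,t)$ be the largest number of edges in a bipartite graph with $m$ left and $n$ right vertices in which no $s$ left vertices have $t$ common neighbours. Let $\mathrm{ex}(n,K_{s,t})$ be the largest number of edges in a $K_{s,t}$-free graph on $n$ vertices. Kővári, Sós and Turán [KST] proved
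$$z(m,n;s,t)=O(mn^{1-1/s}+n),\qquad \mathrm{ex}(n,K_{s,t})=O(n^{2-1/s}).$$
In such estimates the implied constants may depend on every parameter except $m$ and $n$.

Let $\alpha(s,t)$ be the supremum of all $a$ such that $z(m,n;s,t)=\Omega(mn^{1-1/s})$ for $1\le m\le n^a$. Exchanging the two sides gives $z(m,n;s,t)=O(nm^{1-1/t}+m)$, so $\alpha(s,t)\le t/s$. Conlon [Co, Question 1.1] asked whether the lower bound holds in the whole range $m\le n^{t/s}$.

### Previous results

* Alon, Mellinger, Mubayi and Verstraëte [AMMV] proved $\alpha(2,t)=t/2$.
* For $s\ge3$, Conlon [Co] proved $\alpha(s,t)\ge t^{1/(s-1)}/(s(s-1))$, and Bukh [Bu] proved $\alpha(s,t)\ge c_s t^{1/(1+2\log s)}$.
* Alon, Rónyai and Szabó [ARS], building on [KRS], proved $\mathrm{ex}(n,K_{s,t})=\Theta(n^{2-1/s})$ for $t>(s-1)!$. Bukh [Bu] proved it for $t>9^{s+o(s)}$.
* For fixed $k\ge3$, Bukh [Bu] proved $\alpha(s,t)\ge s^{k-2-o(1)}$ for $t>k^{s+o(s)}$. In particular, $z(n,n;s,t)=\Theta(n^{2-1/s})$ for $t>3^{s+o(s)}$.

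These are the best bounds known to me. Chen, Liu, Yang and Ye [CLYY] extend Bukh's method to hypergraphs. I have seen only parts of the latest version of their preprint, so the comparisons here are with [Co] and [Bu].

### New results

**Theorem 1.** For every fixed $s\ge3$, as $t\to\infty$,
$$(1-o(1))\,\frac{t}{(s-1)\,s!}\ \le\ \alpha(s,t)\ \le\ \frac ts .$$
Thus $\alpha(s,t)=\Theta_s(t)$.

For $s=3$, the lower bound rises from order $\sqrt t$ to $(1-o(1))t/12$.

**Theorem 2.** Let $s\ge2$ and $r=\lceil(2s^2)^{1/3}\rceil$. If $t>2^{\lceil 9s/4\rceil+3}s^{6r}$, then $\mathrm{ex}(n,K_{s,t})=\Theta(n^{2-1/s})$. In particular, this holds for $t\ge4.76^s$ when $s$ is large.

**Theorem 3.** Let $s,k,T\ge2$ be integers and $r=\lceil(k!\,sT)^{1/(k+1)}\rceil$. If $t>k^s(sT)^{3r}$, then $z(m,n;s,t)=\Omega(mn^{1-1/s})$ for $m\le n^{T/s}$. In particular, $z(n,n;s,t)=\Theta(n^{2-1/s})$ for $t>2^{s+O(s^{2/3}\log s)}$.

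Following [BBK], we construct our graphs over $\mathbb C$ and then pass to finite fields. For integers $s,T\ge2$, a *$(T,s)$-relation* consists of complex affine varieties $X,Y$ of dimensions $T,s$ and a closed subvariety $E\subset X\times Y$ of dimension at least $T+s-1$. We regard it as a bipartite graph with edge set $E$.

Let $D(s,T)$ be the least $D$ such that, in some $(T,s)$-relation, any $s$ distinct points of $X$ have at most $D$ common neighbours. The next theorem shows that Theorems 1 and 3 nearly exhaust this class of constructions.

**Theorem 4.**

(a) Fix $k\ge2$ and $0<\varepsilon\le1$. If $s^{k-1}\le T\le s^{k-\varepsilon}$, then $D(s,T)=k^{s+o(s)}$ as $s\to\infty$. In particular, $D(s,s)=2^{s+o(s)}$.

(b) For fixed $s\ge3$ and $T\to\infty$,
$$(1-o(1))(s-1)!\,T\le D(s,T)\le(1+o(1))(s-1)(s-1)!\,T.$$

We do not prove Conlon's exact value $t/s$, whose case $t=s$ is the classical Zarankiewicz conjecture. By Theorem 4(b), complex relations cannot reach that value when $s\ge3$ and $t$ is large.

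### Method and credit

Kaplan and Matei [KM] count pairs of plane cubics by their number of common zeros. They first separate the pairs with a common component, so that Bézout's theorem controls the rest. They then identify configurations that fail to impose independent conditions with words of a dual Reed–Muller code. The MacWilliams identity links these words to the forms.

Two of our lemmas resemble these steps, keeping track only of dimensions. Lemma 7 bounds the tuples with an excess common component. In Lemma 11 we use MacWilliams duality to count dependent configurations from the ranks of quadratic forms.

Three devices come from earlier work on $K_{s,t}$. Graphs of functions serve as neighbourhoods, as in [Co]. We add dimensions and then cut them away, and we use varieties on which any $s$ points are independent, both as in [Bu].

There are two further ingredients. The first is an abelian variety on which every curve imposes almost the maximum number of conditions (Proposition 9). The second is an inexpensive enlargement of a linear system, which allows quadrics to replace cubics (Proposition 10).

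## 2. Preliminaries

Varieties are complex, quasi-projective and possibly reducible. "General" means outside a proper Zariski-closed subset. A set of negative dimension is empty.

Let $V$ be a finite-dimensional space of polynomials, or of sections of a line bundle. A set $Z$ *imposes $h$ conditions* on $V$ if the members of $V$ vanishing on $Z$ form a subspace of codimension $h$.

We use four standard facts.

* **(C)** Images of constructible sets are constructible. So are loci defined by the dimension of a fibre.
* **(H)** Suppose a space of polynomials contains all polynomials of degree at most $1$. Then its general member cuts a given locally closed subvariety of affine space, of dimension $e\ge1$, in a nonempty subvariety of dimension $e-1$.
* **(I)** An irreducible $e$-dimensional subvariety of affine space imposes at least $\binom{e+k}{k}$ conditions on polynomials of degree at most $k$. Indeed, some $e$ coordinates are algebraically independent on it.
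* **(B)** Take sections of $N$ line bundles on a smooth projective $N$-fold. Suppose their common zero set is finite, or the bundles are globally generated. Then the number of isolated common zeros is at most the intersection number of the bundles [Fu, Chapters 8 and 12].

**Lemma 5.** If $t>D(s,T)$, then $z(m,n;s,t)=\Omega(mn^{1-1/s})$ for $1\le m\le n^{T/s}$. If, in some $(s,s)$-relation, any $s$ distinct points on either side have fewer than $t$ common neighbours, then $\mathrm{ex}(n,K_{s,t})=\Omega(n^{2-1/s})$.

*Proof.* Fix the numbers of variables and equations, and the degrees, used to define $X,Y,E$. The existence of a relation with these parameters and the required properties is a first-order sentence about algebraically closed fields. It holds in $\mathbb C$, so it holds in $\overline{\mathbb F}_p$ for all large $p$.

Fix one such relation over $\overline{\mathbb F}_p$. Choose $\mathbb F_{q_0}$ over which it and all its components are defined. By the Lang–Weil estimate [LW], there is a constant $C$ such that, for all large powers $q$ of $q_0$,
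$$|X(\mathbb F_q)|\le Cq^T,\qquad |Y(\mathbb F_q)|\le Cq^s,\qquad |E(\mathbb F_q)|\ge \tfrac12q^{T+s-1}.$$

We may assume $n$ is large. Take the largest such $q$ with $2Cq^s\le n$. Then $q=\Omega(n^{1/s})$, and the second assertion follows by adding isolated vertices.

For the first assertion, if $m\le|X(\mathbb F_q)|$, keep the $m$ left vertices of highest degree. They meet at least $mq^{s-1}/(2C)$ edges. Otherwise keep the whole graph, and note that $q^{T+s-1}=\Omega(mn^{1-1/s})$ because $m\le n^{T/s}$. ∎

**Lemma 6.** Let $P$ be a vector space, and let $S$ and $Z\subset S\times P$ be constructible. Suppose every fibre of $Z$ over $S$ has codimension at least $c$ in $P$. Then the fibre of $Z$ over a general $p\in P$ has dimension at most $\dim S-c$.

*Proof.* We have $\dim Z\le\dim S+\dim P-c$. Apply the theorem on fibre dimensions to $Z\to P$. ∎

Arguments like the next one appear in [Bu] and [Ts].

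**Lemma 7 (common components).** Let $V$ be a space of polynomials or sections on a variety $W$ of dimension at most $N$. Let $B\subset V^a$ be constructible. Suppose every $(f_1,\dots,f_a)\in B$ vanishes on some irreducible closed $Z\subset W$ that has dimension at least $e$ and imposes at least $h\ge0$ conditions on $V$. Then
$$\operatorname{codim}B\ge(a-N+e)h.$$

*Proof.* Assume $B\neq\emptyset$. Let $k_0\subset\mathbb C$ be a countable algebraically closed field over which $W,V,B$ are defined. Choose $f\in B$ whose coordinates have transcendence degree $\dim B$ over $k_0$, and let $Z$ be as in the hypothesis. Let $k_i$ be the algebraic closure of $k_0(f_1,\dots,f_i)$.

Let $W_0$ be a component of $W$ containing $Z$. Inductively, let $W_i$ be a component of $W_{i-1}\cap\{f_i=0\}$ containing $Z$. Then $W_i$ is defined over $k_i$.

The dimension drops at most $N-e$ times along this chain. So $f_i$ vanishes on $W_{i-1}$ for at least $a-N+e$ indices $i$. For each such index, $f_i$ lies in a subspace of $V$ that is defined over $k_{i-1}$. This subspace has codimension at least $h$, since $W_{i-1}\supset Z$. Hence $\operatorname{trdeg}(k_i/k_{i-1})\le\dim V-h$.

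For the other indices this transcendence degree is at most $\dim V$. Summing over $i$ proves the lemma. ∎

**Lemma 8.** Let $B\subset V^s$ be constructible of codimension greater than $(s-1)T$. Let $\varphi:\mathbb C^T\to V$ be a general polynomial map of degree at most $s-1$. Then there is a nonempty affine open $X\subset\mathbb C^T$ such that $(\varphi(x_1),\dots,\varphi(x_s))\notin B$ for all distinct $x_1,\dots,x_s\in X$.

*Proof.* For distinct $x_1,\dots,x_s$, the linear map $\varphi\mapsto(\varphi(x_i))_i$ is onto $V^s$. By Lemma 6, for general $\varphi$ the tuples of distinct points sent into $B$ form a set of dimension less than $sT-(s-1)T=T$. Remove from $\mathbb C^T$ a hypersurface containing the first entries of all these tuples. ∎

## 3. Abelian varieties and the proof of Theorem 1

A line imposes only $k+1$ conditions on polynomials of degree $k$ in $g$ variables, while the Bézout number is $k^g$. This gap causes the exponent $1/(s-1)$ in Conlon's bound. On a suitable abelian variety the two quantities are proportional.

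**Proposition 9.** For $g,d\ge2$ there is a $g$-dimensional abelian variety $A$ with an ample line bundle $L$ such that $h^0(L)=d$, $L^g=g!\,d$, and every irreducible curve $C\subset A$ imposes at least
$$d-4^{g-1}g\,d^{1-1/g}$$
conditions on $H^0(A,L)$.

*Proof.* We write $\equiv$ for numerical equivalence and $\tau_a$ for translation by $a$. Standard facts on abelian varieties are taken from [BL].

**Construction.** Let $(A',L')$ be a very general polarized abelian variety of dimension $g$ and type $(1,d,\dots,d)$. Then $L'^g=g!\,d^{g-1}$. Its Picard number is one and $L'$ is primitive, so $\mathrm{NS}(A')=\mathbb Z L'$.

Let $\rho$ be the blow-up of $A'$ at $0$, with exceptional divisor $\mathcal E$. The Seshadri constant $\epsilon$ of $L'$ is the largest real number for which $\rho^*L'-\epsilon\mathcal E$ is nef. Bauer [Ba, Theorem 1] proved that a very general polarized abelian variety of any given type satisfies
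$$\epsilon\ge\tfrac14\,(2L'^g)^{1/g}.\tag{1}$$

Write $A'=\mathbb C^g/\Lambda'$. Choose a symplectic basis $e_i,f_i$ of $\Lambda'$ in which the Riemann form satisfies $\omega'(e_1,f_1)=1$ and $\omega'(e_i,f_i)=d$ for $i\ge2$. Let $\Lambda$ be generated by $de_1$, $df_1$ and the $e_i,f_i$ with $i\ge2$. Put $A=\mathbb C^g/\Lambda$.

The form $\omega=\omega'/d$ is integral on $\Lambda$, of type $(1,\dots,1,d)$. Let $L$ be a line bundle on $A$ with this form. It is ample, with $h^0(L)=d$ and $L^g=g!\,d$.

The isogeny $\pi:A\to A'$ satisfies $\pi^*L'\equiv dL$. The $\omega$-dual lattice of $\Lambda$ is $\Lambda'$, so
$$K:=\ker\pi=\{a\in A:\tau_a^*L\cong L\}.$$
Since $\pi$ is an étale Galois cover, we obtain:

$(\ast)$ Every $K$-invariant effective divisor $F$ on $A$ equals $\pi^*F'$ for an effective divisor $F'\equiv jL'$, where $j\ge0$ is an integer. In particular, $F\equiv jdL$.

Let $\theta=(\theta_1,\dots,\theta_d)$ be a basis of $H^0(A,L)$. For $a\in A$, the vector $\theta(a)\in\mathbb C^d$ is defined up to a nonzero scalar. Fix an irreducible curve $C$, and put
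$$S_w=\operatorname{span}\{\theta(c+w):c\in C\}\quad(w\in A),\qquad h=\max_w\dim S_w\ge1.$$
The curve $C$ imposes exactly $\dim S_0$ conditions.

For $\mathbf c=(c_1,\dots,c_h)\in C^h$, put
$$\sigma_{\mathbf c}(w)=\theta(c_1+w)\wedge\dots\wedge\theta(c_h+w).$$
This is a section of $L_{\mathbf c}\otimes\bigwedge^h\mathbb C^d$, where $L_{\mathbf c}=\bigotimes_i\tau_{c_i}^*L\equiv hL$. It is nonzero for $\mathbf c$ in a dense open subset of $C^h$, and we consider only such $\mathbf c$.

Translation by an element of $K$ changes $\theta$ by an invertible constant matrix $R$. It therefore changes $\sigma_{\mathbf c}$ by $\bigwedge^hR$. So the largest effective divisor $F_{\mathbf c}$ contained in the zero scheme of $\sigma_{\mathbf c}$ is $K$-invariant.

**Step 1: $h=d$.** Suppose $h<d$. By $(\ast)$, $F_{\mathbf c}\equiv jdL$. The bundle $L_{\mathbf c}(-F_{\mathbf c})\equiv(h-jd)L$ has a nonzero section, so $h\ge jd$. Hence $j=0$ and $F_{\mathbf c}=0$. Thus $\sigma_{\mathbf c}$ vanishes only in codimension at least two.

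Wherever $\sigma_{\mathbf c}(w)\ne0$, it spans the line $\bigwedge^hS_w$, which does not depend on $\mathbf c$. So, for any two choices $\mathbf c,\mathbf c'$, the bundles $L_{\mathbf c}^{-1}$ and $L_{\mathbf c'}^{-1}$ are identified with the same line subbundle outside a set of codimension at least two. As $A$ is smooth, $L_{\mathbf c}\cong L_{\mathbf c'}$.

By the theorem of the square, $\sum c_i-\sum c_i'\in K$. But $K$ is finite, while $\sum c_i$ takes infinitely many values on a dense open subset of $C^h$. This contradiction proves $h=d$.

**Step 2: the rank at $w=0$.** Now $\sigma_{\mathbf c}$ is a nonzero $d\times d$ determinant, with divisor $F_{\mathbf c}\equiv dL$. By $(\ast)$, $F_{\mathbf c}=\pi^*F'$ with $F'\equiv L'$.

A determinant vanishes to order at least the corank of its matrix. Since $\pi$ is étale,
$$\mu:=\operatorname{mult}_0F'\ge d-\dim S_0.$$
The divisor $\rho^*F'-\mu\mathcal E$ is effective, so
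$$0\le(\rho^*F'-\mu\mathcal E)\cdot(\rho^*L'-\epsilon\mathcal E)^{g-1}=L'^g-\mu\epsilon^{g-1}.$$
By (1), $\mu\le4^{g-1}(g!\,d^{g-1})^{1/g}\le4^{g-1}g\,d^{1-1/g}$. ∎

**Proof of Theorem 1.** Put $g=s-1$. We claim that
$$D(s,T)\le g!\,d\qquad\text{whenever}\qquad d-4^{g-1}g\,d^{1-1/g}>gT.\tag{2}$$

Take $(A,L)$ from Proposition 9 and let $V=H^0(A,L)$. Let $B\subset V^s$ consist of the tuples for which $f_1-f_s,\dots,f_g-f_s$ have infinitely many common zeros. Such a zero set contains a curve. Apply Lemma 7 to the differences, with $a=N=g$ and $e=1$. It gives $\operatorname{codim}B>gT$.

Take $\varphi$ and $X$ from Lemma 8. The set $A^\circ=\{\theta_1\ne0\}$ is affine because $L$ is ample. Put
$$Y=A^\circ\times\mathbb C,\qquad E=\bigl\{(x,(a,w)):w=(\varphi(x)/\theta_1)(a)\bigr\}.$$
Then $E\cong X\times A^\circ$ has dimension $T+s-1$.

The common neighbours of distinct $x_1,\dots,x_s$ correspond to the common zeros in $A^\circ$ of the $g$ sections $\varphi(x_i)-\varphi(x_s)$. These sections have finitely many common zeros on $A$, hence at most $L^g=g!\,d$ by (B). This proves (2).

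Given large $t$, take $d=\lfloor(t-1)/g!\rfloor$ and the largest integer $T$ allowed by (2). Then $t>D(s,T)$ and $T=(1-o(1))\,t/(g\cdot g!)$. Lemma 5 gives
$$\alpha(s,t)\ge \frac Ts=(1-o(1))\frac{t}{(s-1)\,s!}.$$
The upper bound was noted in the introduction. ∎

## 4. Enlarging a linear system and the proof of Theorem 3

There are too few quadrics in $s$ variables to apply Lemma 8 with $T=s$. We add a small number of variables that may appear with high degree.

**Proposition 10.** Let $s,k\ge2$ and $M\ge s+1$ be integers, and let $r=\lceil(k!\,M)^{1/(k+1)}\rceil$. Let $W$ be an $s$-dimensional affine open subset of the common zero set in $\mathbb C^b$ of $b-s$ polynomials of degree at most $k$. Let $V$ be the space of polynomials in $(y,u)\in\mathbb C^b\times\mathbb C^r$ of degree at most $k$ in $y$ and at most $M$ in $u$.

Then there are an irreducible closed $Y\subset W\times\mathbb C^r$ of dimension $s$, and a constructible $B\subset V^s$ of codimension greater than $M$, such that every tuple outside $B$ has at most $k^bM^{3r}$ common zeros on $Y$.

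*Proof.* Put $U=W\times\mathbb C^r$. For $f\in V^s$, let $Z(f)\subset U$ be its common zero set.

**Step 1: the $f$ with $\dim Z(f)>r$ have codimension greater than $M$.** Let $B_1$ consist of those $f$ for which $Z(f)$ meets some fibre $W\times\{u_0\}$ in dimension at least $r+1$. Put $h=\binom{r+1+k}{k}$, so that $h\ge r^k/k!+1$.

For fixed $u_0$, use (I) and Lemma 7 with $a=N=s$ and $e=r+1$. The corresponding $f$ have codimension at least $(r+1)h$. Letting $u_0$ vary, we get
$$\operatorname{codim}B_1\ge(r+1)h-r>r(h-1)\ge r^{k+1}/k!\ge M.$$

Let $B_2$ consist of those $f\notin B_1$ with $\dim Z(f)\ge r+1$. For such $f$, take a component of $Z(f)$ of dimension at least $r+1$. Some coordinate $u_i$ is nonconstant on it. Then $1,u_i,\dots,u_i^M$ are linearly independent on it, so it imposes at least $M+1$ conditions on $V$. Lemma 7 with $a=s$, $N=s+r$ and $e=r+1$ gives $\operatorname{codim}B_2\ge M+1$.

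**Step 2: cutting down.** Let $G$ be the space of polynomials of degree at most $M$ in $y$ and at most $M$ in $u$. By (I), every irreducible positive-dimensional subvariety of $U$ imposes at least $M+1$ conditions on $G$.

For $f\notin B_1\cup B_2$, apply Lemma 7 on $Z(f)$, with $a=N=r$ and $e=1$. The tuples $\gamma\in G^r$ with infinitely many common zeros on $Z(f)$ have codimension greater than $M$.

Together with Step 1, this shows that the pairs $(f,\gamma)$ with infinitely many common zeros on $U$ have codimension greater than $M$ in $V^s\times G^r$. Fix a general $\gamma$, and let $B\subset V^s$ be the fibre of this set over $\gamma$. Then $\operatorname{codim}B>M$. By (H), the zero set of $\gamma$ in $U$ has dimension $s$. Let $Y$ be one of its $s$-dimensional components.

**Step 3: counting zeros.** Let $f\notin B$. Its zeros on $Y$ are isolated solutions in $\mathbb P^b\times\mathbb P^r$ of a system consisting of

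* $b-s$ equations of bidegree $(k,0)$,
* $s$ equations of bidegree $(k,M)$,
* $r$ equations of bidegree $(M,M)$.

By (B), their number is at most the coefficient of $\xi^b\eta^r$ in $(k\xi)^{b-s}(k\xi+M\eta)^s(M\xi+M\eta)^r$. This coefficient is
$$\sum_j\binom sj\binom r{r-j}k^{b-j}M^{j+r}\le k^bM^{2r}\binom{s+r}{r}\le k^bM^{3r},$$
since $\binom{s+r}r\le(s+1)^r\le M^r$. ∎

**Proof of Theorem 3.** Apply Proposition 10 with $b=s$, $W=\mathbb C^s$ and $M=sT$. Take $\varphi$ and $X$ from Lemma 8, and put
$$E=\{(x,p)\in X\times Y:\varphi(x)(p)=0\}.$$

By (H), there is a dense open subset of $V$ whose members have an $(s-1)$-dimensional zero set on $Y$. Since $\varphi$ is general, $\varphi(0)$ lies in this subset. Hence so does $\varphi(x)$ for general $x$, and $\dim E\ge T+s-1$.

Any $s$ distinct points of $X$ give a tuple outside $B$. Therefore
$$D(s,T)\le k^s(sT)^{3r}.\tag{3}$$
Now apply Lemma 5. The balanced case is $k=2$, $T=s$. ∎

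## 5. Dual codewords and the proof of Theorem 2

To exclude both orientations of $K_{s,t}$, we need a variety of low degree on which any $s$ points impose independent conditions on quadrics.

Call a tuple of distinct points of $\mathbb C^b$ a *circuit* if it fails to impose independent conditions on polynomials of degree at most $2$, while every proper subtuple does impose them. In the language of [KM], circuits are the minimal supports of words in the dual of the quadratic Reed–Muller code. Let $\Phi_j\subset(\mathbb C^b)^j$ be the constructible set of circuits of size $j$.

**Lemma 11.** $\dim\Phi_j\le j(b+1)/2+(j-1)^2/8$.

*Proof.* Put $\ell=b+1$. Let $\Sigma$ be the scheme over $\mathbb Z$ of tuples $(v_1,\dots,v_j)$ of vectors of length $\ell$ with $\sum_i v_iv_i^{\mathsf T}=0$.

The evaluation functionals of a circuit $(p_1,\dots,p_j)$ satisfy a linear relation with all coefficients $\lambda_i\neq0$. The vectors $v_i=\sqrt{\lambda_i}\,(1,p_i)$ then give a point of $\Sigma(\mathbb C)$. So $\Phi_j$ lies in the image of an open subset of $\Sigma_{\mathbb C}$ under dehomogenization. It suffices to bound $\dim\Sigma_{\mathbb C}$.

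Let $q$ be odd, and let $\psi$ be a nontrivial additive character of $\mathbb F_q$. A tuple lies in $\Sigma(\mathbb F_q)$ exactly when $\sum_iQ(v_i)=0$ for every quadratic form $Q$ on $\mathbb F_q^\ell$. Orthogonality of characters gives the MacWilliams-type identity
$$|\Sigma(\mathbb F_q)|=q^{-\ell(\ell+1)/2}\sum_Q\Bigl(\sum_{v\in\mathbb F_q^\ell}\psi(Q(v))\Bigr)^j.$$

If the radical of $Q$ has dimension $\kappa$, the inner Gauss sum has absolute value $q^{(\ell+\kappa)/2}$. Choosing the radical and then a form on the quotient shows that the number of such $Q$ is
$$O_\ell\bigl(q^{\kappa(\ell-\kappa)+(\ell-\kappa)(\ell-\kappa+1)/2}\bigr)=O_\ell\bigl(q^{\ell(\ell+1)/2-\kappa(\kappa+1)/2}\bigr).$$
Therefore
$$|\Sigma(\mathbb F_q)|=O_\ell\Bigl(\max_\kappa q^{\,j\ell/2+\kappa(j-1-\kappa)/2}\Bigr)=O_\ell\bigl(q^{\,j\ell/2+(j-1)^2/8}\bigr).$$
By Lang–Weil, the last exponent bounds $\dim\Sigma_{\overline{\mathbb F}_p}$ for every odd $p$. For large $p$ this dimension equals $\dim\Sigma_{\mathbb C}$. ∎

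**Lemma 12.** Let $b=\lceil9s/4\rceil+3$. The common zero set of $b-s$ general quadratic polynomials on $\mathbb C^b$ has an $s$-dimensional affine open subset $W$ containing no circuit of size at most $s$.

*Proof.* The zero set $W_0$ has dimension $s$ by (H). Products of two linear polynomials separate any three points, so every circuit has size at least $4$.

Let $4\le j\le s$. A circuit of size $j$ imposes exactly $j-1$ conditions on each of the $b-s$ polynomials. Lemmas 6 and 11 give
$$\dim(\Phi_j\cap W_0^j)\le\frac{j(b+1)}2+\frac{(j-1)^2}8-(j-1)(b-s)=s+\frac{(j+1)^2}{8}-\frac{(j-2)(b-2s)}2 .$$
This is less than $s$, because
$$\frac{(j+1)^2}{j-2}=j+4+\frac9{j-2}<s+12\le4(b-2s).$$

So the points of $W_0$ that belong to a circuit in $W_0$ of size at most $s$ form a set of dimension less than $s$. Remove a hypersurface that contains this set but no $s$-dimensional component of $W_0$. ∎

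**Proof of Theorem 2.** Apply Proposition 10 to this $W$, with $k=2$ and $M=s^2$, to obtain $V$, $Y$ and $B$.

We first check that any distinct points $p_1,\dots,p_s\in Y$ impose independent conditions on $V$. Write $p_i=(y_i,u_i)$. By Lemma 12, some polynomial of degree at most $2$ in $y$ is nonzero at $y_1$ and vanishes at every $y_i\ne y_1$. Some polynomial of degree at most $s-1$ in $u$ is nonzero at $u_1$ and vanishes at every $u_i\ne u_1$. Their product lies in $V$, is nonzero at $p_1$, and vanishes at $p_2,\dots,p_s$. The same argument applies to each index.

Regard $F\in V\otimes V$ as a function on $Y\times Y$. For distinct $p_1,\dots,p_s$, the linear map
$$F\mapsto\bigl(F(p_1,\cdot),\dots,F(p_s,\cdot)\bigr)\in V^s$$
is therefore surjective. The preimage of $B$ has codimension greater than $s^2=\dim Y^s$. By Lemma 6, a general $F$ sends no tuple of distinct points into $B$. The same holds with the two arguments of $F$ exchanged.

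Let $E=\{F=0\}\subset Y\times Y$. For a fixed point $p_0$, the polynomial $F(p_0,\cdot)$ is general in $V$. As in the proof of Theorem 3, it follows that $\dim E\ge2s-1$.

In this $(s,s)$-relation, any $s$ distinct points on either side have at most $2^bs^{6r}$ common neighbours. Lemma 5 gives the lower bound, and [KST] gives the upper bound. Finally, $2^{9/4}<4.76$ and $s^{6r}=2^{o(s)}$. ∎

## 6. Optimality and the proof of Theorem 4

**Proposition 13.** Let $s\ge2$ and $k\ge1$.

(i) If $T\ge s$, then $D(s,T)\ge2^{s-2}$.

(ii) If $T>\binom{s-1+k}{k}$, then $D(s,T)\ge(k+1)^{s-1}$.

*Proof.* Let $(X,Y,E)$ be a $(T,s)$-relation. Replace $E$ by a component of largest dimension, and replace $X,Y$ by the closures of its projections. If now $E=X\times Y$, then both factors are infinite, and some $s$ points have infinitely many common neighbours. Otherwise $\dim X=T$, $\dim Y=s$, and $E$ is a hypersurface dominating both factors.

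At a general point of $E$, all three varieties are smooth and both projections are submersions. So there are local holomorphic coordinates $(u,w)\in\mathbb C^{s-1}\times\mathbb C$ on $Y$ in which $E$ is given by
$$w=f(x,u),\qquad d_xf\neq0 .$$
Here $x$ ranges over a ball $\Omega$ in $X$, and $u$ ranges over a ball about $0$. For $\mathbf x=(x_1,\dots,x_s)\in\Omega^s$, put
$$G_i(\mathbf x,u)=f(x_i,u)-f(x_s,u)\qquad(1\le i<s).$$
Distinct solutions $u$ of $G(\mathbf x,u)=0$ give distinct common neighbours of $x_1,\dots,x_s$.

**A zero of high multiplicity.** Every nonempty fibre of a holomorphic map $\Omega\to\mathbb C^N$ with $N<T$ has positive dimension.

In case (ii), apply this to the Taylor coefficients of $f(x,\cdot)$ at $0$ of order at most $k$. There are $\binom{s-1+k}k$ of them. We obtain distinct $x_1,\dots,x_s$ for which every $G_i(\mathbf x,\cdot)$ vanishes to order at least $k+1$ at $0$.

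In case (i), apply it to the $s-1$ quantities $f(x,0)$ and $\partial_{u_j}f(x,0)$ for $j\le s-2$. We obtain distinct $x_1,\dots,x_s$ for which every $G_i(\mathbf x,\cdot)$ vanishes at $0$ and has linear part a multiple of $u_{s-1}$. After an invertible linear change of the equations, $s-2$ of them vanish to order at least $2$.

If $0$ is not an isolated zero, there are infinitely many common neighbours. Otherwise its multiplicity $\mu$ is at least the product of the orders of vanishing [Fu, §12.4]. So $\mu\ge2^{s-2}$ in case (i), and $\mu\ge(k+1)^{s-1}$ in case (ii).

**Splitting the zero.** For $\mathbf x'$ near $\mathbf x$, the system $G(\mathbf x',\cdot)=0$ has $\mu$ zeros near $0$, counted with multiplicity.

The set $\{(\mathbf x',u):G(\mathbf x',u)=0\}$ is a manifold. Indeed, for $i<s$ the variable $x_i$ occurs only in $G_i$, and $d_xf\ne0$. By Sard's theorem, its projection to $\Omega^s$ has regular values arbitrarily near $\mathbf x$. At such a value all zeros are simple. We thus obtain $s$ distinct points with at least $\mu$ common neighbours. ∎

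**Proof of Theorem 4.**

(a) If $T\le s^{k-\varepsilon}$, then $r=O(s^{1-\varepsilon/(k+1)})$ in (3). Hence $D(s,T)\le k^{s+o(s)}$. For $k=2$, the lower bound is Proposition 13(i). For $k\ge3$ we have $\binom{s+k-2}{k-1}<s^{k-1}\le T$. So Proposition 13(ii), with $k-1$ in place of $k$, gives $D(s,T)\ge k^{s-1}$.

(b) The upper bound follows from (2). For the lower bound, take the largest $k$ with $\binom{s-1+k}{k}<T$. Then $k^{s-1}=(1+o(1))(s-1)!\,T$, and Proposition 13(ii) applies. ∎

Theorem 4 concerns relations that avoid $K_{s,t}$ over $\mathbb C$. It places no restriction on arbitrary graphs.

## References

[AMMV] N. Alon, K. Mellinger, D. Mubayi, J. Verstraëte, *The de Bruijn–Erdős theorem for hypergraphs*, Des. Codes Cryptogr. 65 (2012), 233–245.

[ARS] N. Alon, L. Rónyai, T. Szabó, *Norm-graphs: variations and applications*, J. Combin. Theory Ser. B 76 (1999), 280–290.

[Ba] T. Bauer, *Seshadri constants and periods of polarized abelian varieties*, Math. Ann. 312 (1998), 607–623.

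[BBK] P. Blagojević, B. Bukh, R. Karasev, *Turán numbers for $K_{s,t}$-free graphs: topological obstructions and algebraic constructions*, Israel J. Math. 197 (2013), 199–214.

[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[Bu] B. Bukh, *Extremal graphs without exponentially small bicliques*, Duke Math. J. 173 (2024); arXiv:2107.04167.

[CLYY] Q. Chen, H. Liu, Y. Yang, K. Ye, *Random algebraic constructions for extremal and Ramsey problems*, arXiv:2510.07997.

[Co] D. Conlon, *Some remarks on the Zarankiewicz problem*, Math. Proc. Cambridge Philos. Soc. 173 (2022); arXiv:2007.12816.

[Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.

[KM] N. Kaplan, V. Matei, *Counting plane cubic curves over finite fields with a prescribed number of rational intersection points*, arXiv preprint, 2020.

[KRS] J. Kollár, L. Rónyai, T. Szabó, *Norm-graphs and bipartite Turán numbers*, Combinatorica 16 (1996), 399–406.

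[KST] T. Kővári, V. T. Sós, P. Turán, *On a problem of K. Zarankiewicz*, Colloq. Math. 3 (1954), 50–57.

[LW] S. Lang, A. Weil, *Number of points of varieties in finite fields*, Amer. J. Math. 76 (1954), 819–827.

[Ts] D. Tseng, *Collections of hypersurfaces containing a curve*, Int. Math. Res. Not. (2020).
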